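\documentclass[11pt]{amsart}
\usepackage{enumerate,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{questionstar}[theorem]{Question}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\onto}{\overset{\textnormal{\tiny onto}}{\longrightarrow}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\id}{id}
\def\le{\leqslant}
\def\ge{\geqslant}
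\begin{document}

\title{$\CC^1$-approximation of Sobolev homeomorphisms in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a $\W^{1,p}$-homeomorphism between open subsets of $\R^n$, $n\ne4$, whose Jacobian is nonzero almost everywhere. If $p>n$, then on compactly contained subsets $h$ is a limit of $\CC^1$-homeomorphisms in the Sobolev norm. If $p>n-1$, it is a limit of countably piecewise affine homeomorphisms. Nothing is assumed about the inverse of $h$.
\end{abstract}
\maketitle

\section{Introduction}

A Sobolev mapping is made smooth by averaging its values, and averaging does not respect injectivity. In nonlinear elasticity injectivity is part of the model. The admissible deformations have a positive Jacobian almost everywhere, and their continuity is usually secured by a $\W^{1,p}$-bound with $p>n$. One would like to know that regular deformations are dense among them. This is the Ball--Evans problem.

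\begin{question}\cite{Ba1,Ba2}
Is an injective mapping of class $\W^{1,p}(\X,\R^n)$ a limit, in the norm of this space, of injective mappings that are smooth, or piecewise affine?
\end{question}

In the plane, approximating diffeomorphisms were constructed by Iwaniec, Kovalev and Onninen~\cite{IKO} for $1<p<\infty$ and by Hencl and Pratelli~\cite{HP} for $p=1$. The preprints~\cite{O1,O2} do the same for $n=3$. For $n\ge4$ and $p<\lfloor n/2\rfloor$ there are counterexamples~\cite{HV,CHT}. The positive Sobolev results known to us for $n\ge4$ start from a mapping that is already piecewise affine on a locally finite triangulation. It can be approximated by injective $\CC^1$-mappings~\cite{CS}, and by diffeomorphisms if $n=4$~\cite{CDV}. We also mention~\cite{DRS}, where bi-Lipschitz mappings are approximated uniformly on large subsets, and the survey~\cite{He}. Here we treat general deformations in all dimensions $n\ge5$.

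Throughout, $\X,\Y\subset\R^n$ are open, $n\ge2$, and $p$ is finite. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ne4$ and $p>n$. Let $h\colon\X\onto\Y$ be a homeomorphism in $\W^{1,p}_{\loc}(\X,\R^n)$ with $\det Dh\ne0$ almost everywhere, and let $\X'\Subset\X$ be open. Then there are injective mappings $h_\ell\in\CC^1(\X',\R^n)$, $\ell=1,2,\dots$, such that
\begin{enumerate}[(i)]
\item $h_\ell\to h$ uniformly on $\X'$;
\item $\norm{Dh_\ell-Dh}_{\LL^p(\X')}\to0$;
\item $h_\ell$ is a $\CC^\infty$-diffeomorphism outside a relatively closed set of measure zero;
\item if $h$ is a $\CC^\infty$-diffeomorphism outside a compact subset of $\X$, then one may take $\X'=\X$, with $h_\ell(\X)=\Y$ and $h_\ell=h$ outside a compact set.
\end{enumerate}
\end{theorem}

Call a mapping \emph{countably piecewise affine} if it is affine on each of countably many disjoint open cubes which cover almost all of its domain. For this kind of approximation the range of exponents is larger, and the target is always preserved.

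\begin{theorem}\label{affine}
Let $n\ne4$ and $p>n-1$. Let $h\colon\X\onto\Y$ be a homeomorphism in $\W^{1,p}_{\loc}(\X,\R^n)$ with $\det Dh\ne0$ almost everywhere. Then there are countably piecewise affine homeomorphisms $h_\ell\colon\X\onto\Y$ such that
\begin{enumerate}[(i)]
\item $h_\ell-h\in\W^{1,p}_\circ(\X,\R^n)$;
\item $h_\ell-h\to0$ uniformly on $\X$;
\item $\norm{Dh_\ell-Dh}_{\LL^p(\X)}\to0$.
\end{enumerate}
\end{theorem}

A bounded Lipschitz domain admits diffeomorphisms $T_m\to\id$ in $\CC^1$ with $T_m(\overline\X)\subset\X$, and $h\circ T_m\to h$ in $\W^{1,p}(\X)$ for every $h$ in this space. Theorem~\ref{main} therefore gives the following.

\begin{corollary}
Let $\X\subset\R^n$ be a bounded Lipschitz domain, $n\ne4$, $p>n$. Every continuous injective $h\in\W^{1,p}(\X,\R^n)$ with $\det Dh\ne0$ almost everywhere is a $\W^{1,p}(\X)$-limit of injective mappings of class $\CC^1(\overline\X,\R^n)$.
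\end{corollary}

These results do not settle the problem in its strongest form. The derivatives in Theorem~\ref{main} may vanish on a null set, and the cubes in Theorem~\ref{affine} need not be locally finite. Some concession of this kind is to be expected for $n\ge5$, where on general open sets even uniform approximation by diffeomorphisms is obstructed~\cite{KS}. The dimension $n=4$ and Jacobians that vanish on a set of positive measure are not covered.

The proof has two parts. First we make $h$ affine near a typical point. The transition to the affine mapping is assembled from ever smaller copies of $h$, obtained by lifting $h$ through an immersion of a Whitney skeleton. The lifting device is Kirby's~\cite{Ki}, and Sullivan~\cite{Su} used it for bi-Lipschitz mappings. The idea of cutting off a Sobolev homeomorphism by means of an immersed skeleton and the Schoenflies theorem is taken from the three-dimensional work~\cite{O2}, where the intermediate mapping is allowed to collapse balls. We fill the cells injectively, using Stallings' theorem, so that the replacement can be iterated. This proves Theorem~\ref{affine}.

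What remains is a closed null set near which the gradient is discontinuous and possibly unbounded. In the second part we change variables so that the gradient tends to zero there. For this, sets of small density must be expanded in all directions, a task related to Guth's sponge problem~\cite{Gu}. Expansion of volume was studied in the plane in~\cite{FK}. We obtain it from a weak-type estimate, in the spirit of~\cite{DR}.

\section{Immersions, thin sets and preliminaries}

We write $\abs A$ for the operator norm of a matrix, $\abs E$ for Lebesgue measure, $B_r=B(0,r)$, and $N_\delta(E)$ for the open $\delta$-neighborhood of $E$. A cube $Q$ has side $\ell_Q$, and $tQ$ is its concentric dilate. A \emph{motion in} an open set $G\subset\R^k$ is a smooth family $\psi_s$, $0\le s\le1$, of diffeomorphisms of $\R^k$ with $\psi_0=\id$, all equal to the identity outside one compact subset of $G$.

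\subsection{Three facts from topology}
A \emph{formal immersion} on an open subset of $\R^n$ is a pair $(u,A)$ of smooth mappings into $\R^n$ and $GL_n(\R)$. It is \emph{genuine} where $A=Du$.

\begin{theorem}[Hirsch, Gromov; see {\cite[\S7.2]{EM}}]\label{hirsch}
Let $P\subset\R^n$ be a compact polyhedron of dimension less than $n$, and $P_0$ a subpolyhedron. A formal immersion near $P$ which is genuine near $P_0$ can be deformed, through formal immersions near $P$ and without change near $P_0$, into one that is genuine near $P$.
\end{theorem}

\begin{theorem}\label{stallings}
Let $e\colon\mathbb S^{n-1}\times(-1,1)\to\R^n$ be a topological embedding. The bounded component of $\R^n\setminus e(\mathbb S^{n-1}\times\{0\})$ is homeomorphic to $\R^n$ \cite{Br}. If $n\ne4$, it is diffeomorphic to $\R^n$ \textup(see \cite{St} for $n\ge5$ and \cite{Mo,Mu} for $n\le3$\textup).
\end{theorem}

The third fact is the \emph{disk theorem}~\cite{Pa}: two orientation-preserving smooth embeddings of a closed $k$-ball, or cube, into a domain $G\subset\R^k$ are carried one to the other by a motion in $G$.

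\subsection{Filling in a sphere}
The next lemma is the only place where $n\ne4$ is needed.

\begin{lemma}\label{fill}
Let $n\ne4$, $A=\{1\le\abs x\le5\}$, and let $e\in\W^{1,p}(A,\R^n)$ be an embedding with $\abs{e(x)-x}<1/10$ and $\det De\ne0$ a.e. There is an embedding $g\in\W^{1,p}(\overline B_5,\R^n)$ such that $g=e$ for $\abs x\ge4$, $g(B_4)\subset B_{4.1}$, $\det Dg\ne0$ a.e., and
\[\int_{B_5}\abs{Dg}^p\le C(n,p)\int_A\abs{De}^p.\]
\end{lemma}

\begin{proof}
For $2\le t\le4$ let $D_t$ be the bounded component of $\R^n\setminus e(\partial B_t)$. By degree, $B_{t-1/10}\subset D_t\subset B_{t+1/10}$. By the Jordan--Brouwer theorem and invariance of domain, $D_t\setminus\overline D_2=e(\{2<\abs x<t\})$. Hence $K=\overline D_2$ is the intersection of the sets $D_t$, $t>2$.

Each $D_t$ is diffeomorphic to $\R^n$. So $K=\bigcap\Delta_j$ for smooth closed balls with $\Delta_0=\overline B_{2.5}$ and $\Delta_{j}\subset\operatorname{int}\Delta_{j-1}$. Starting from $\Phi_0=\id$, the disk theorem gives diffeomorphisms $\Phi_j$ of $\R^n$ with $\Phi_j=\Phi_{j-1}$ off $\Delta_{j-1}$ and $\Phi_j(\Delta_j)=2^{-j}\Delta_0$. Their limit is a diffeomorphism $\Phi\colon\R^n\setminus K\to\R^n\setminus\{0\}$, equal to the identity off $\Delta_0$.

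We have no bound for $D\Phi$, so we contract the target. Let $P$ be a radial diffeomorphism of $\R^n\setminus\{0\}$ with $P(y)=y$ for $\abs y\ge3.5$ and $\abs{DP}\le C$. On $\Delta_0\setminus\{0\}$ we can make $\abs{DP(y)}$ smaller than any prescribed positive continuous function of $\abs y$. Since $\abs{e(z)}>2.5$ implies $\abs z>2.4$, we can thus arrange that
\[\abs{D(P\circ\Phi)(e(z))}\le C(\abs z-2),\qquad 2<\abs z\le5.\]
Put $\sigma(x)=(2+\abs x/2)\,x/\abs x$ for $0<\abs x\le4$, and $\sigma(x)=x$ otherwise. Then $\abs{D\sigma}\le C/(\abs\sigma-2)$ and $\det D\sigma\ge1/2$. The mapping $g=P\circ\Phi\circ e\circ\sigma$, with $g(0)=0$, is continuous and injective, and $g(B_4)=D_4$. Off the origin it satisfies $\abs{Dg}\le C\,\abs{De}\circ\sigma$. A point is removable for bounded Sobolev functions, and the lemma follows.
\end{proof}

\subsection{Thin sets}
Let $G\subset\R^k$ be bounded and open, $d(x)=\dist(x,\partial G)$, and $r(G)=\max_Gd$. A compact set $E\subset G$ is \emph{$\theta$-thin in $G$} if
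\[\abs{E\cap B(x,d(x)/2)}\le\theta\,d(x)^k\qquad\text{for all }x\in G.\]
By a covering argument, an $L$-bi-Lipschitz mapping of $G$ onto itself changes $\theta$ by at most a factor $C(k,L)$.

\begin{lemma}\label{thin}
Let $\theta>0$.
\begin{enumerate}[(a)]
\item A compact set $E$ with $\abs E\le\eta$, $\eta>0$, is $\theta$-thin in an open set $H$ such that $\abs{\overline H}\le C\eta$ and $H\subset N_{C\eta^{1/k}}(E)$, where $C=C(k,\theta)$.
\item There is $\theta'=\theta'(k,\theta)>0$ such that if $E$ is $\theta'$-thin in $G$, then for some open $H$ the set $E$ is $\theta$-thin in $H$ and $\overline H$ is $\theta$-thin in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E^+$ be a finite union of closed cubes, containing $E$ in its interior and so close to $E$ that $\abs{E^+}\le2\eta$ in (a) and $E^+$ is $2\theta'$-thin in $G$ in (b). Let $H$ be the union of the open balls in which $E^+$ has density greater than $\alpha$. If $x\in H$, the ball $B(x,2\dist(x,\partial H))$ is not one of them. So $E$ is $\theta$-thin in $H$ for a suitable $\alpha=\alpha(k,\theta)$. Every point of $\overline H$ lies in a ball in which $E^+$ has density at least $2^{-k}\alpha$. Now (a) follows from the weak-type inequality for the maximal function.

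For (b), suppose that a ball $B$ contains a point $y\in E^+$ and has radius at least $d(y)/100$. Covering $E^+\cap B$ by balls $B(x,d(x)/2)$ with disjoint fifths gives $\abs{E^+\cap B}\le C\theta'\abs B$. Thus for small $\theta'$ the balls of density at least $2^{-k}\alpha$ are small compared with their distance to $\partial G$. The weak-type inequality, applied locally, shows that $\overline H$ is $C\theta'/\alpha$-thin in $G$.
\end{proof}

We call the set $H$ in (a) an \emph{envelope} of $E$. Note that $r(H)\le C\eta^{1/k}$.

\begin{lemma}\label{field}
There are $\theta,C>0$, depending only on $k$, such that if $F$ is $\theta$-thin in $G$, then some $V\in\CC_\circ^\infty(G,\R^k)$ satisfies $\abs{DV}\le C$, $\abs V\le Cr(G)$, and $\Div V>1$ on $F$.
\end{lemma}

\begin{proof}
First let $F$ be a nonempty compact subset of the unit torus with $\abs F\le1/2$. Let $a$ be the supremum of $\min_F\Div V$ over smooth periodic fields with $\abs{DV}\le1$. We claim that $a\ge c(k)>0$. By separation of convex sets in $\CC(F)$, there is a probability measure $\nu$ on $F$ with $\abs{\int\Div V\,d\nu}\le a\sup\abs{DV}$ for all $V$. The Hahn--Banach theorem gives measures $T_{ij}$, of total variation at most $Ca$, with $\partial_i\nu=\sum_j\partial_jT_{ij}$. After mollification,
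\[\nu_\epsilon-1=\sum_{i,j}\partial_i\partial_j\Delta^{-1}(T_{ij})_\epsilon .\]
The operators on the right are of weak type $(1,1)$, so $\abs{\{\abs{\nu_\epsilon-1}>1/2\}}\le Ca$. For small $\epsilon$ the function $\nu_\epsilon$ vanishes on a set of measure at least $1/4$. This proves the claim.

In the general case take a Whitney partition of unity $\{\zeta_i\}$ in $G$, with $\zeta_i$ supported in a closed cube $Q_i$ of side $\ell_i$, and fix a large integer $N$. The translates of $F\cap Q_i$ by $(\ell_i/N)\mathbb Z^k$ form a periodic set of density at most $CN^k\theta\le1/2$. By the claim there is a periodic field $V_i$ with $\abs{DV_i}\le C$, $\abs{V_i}\le C\ell_i/N$ and $\Div V_i\ge2$ on $F\cap Q_i$. The sum $V=\sum\zeta_iV_i$ over the cubes meeting $F$ has $\Div V\ge2-C/N>1$ on $F$.
\end{proof}

\section{The affine replacement}

Let $\Q_t=[-t,t]^n$.

\begin{proposition}\label{replace}
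Let $n\ne4$, $p\ge1$ and $\epsilon>0$. There are $\delta>0$ and $R>2$ with the following property. Let $f\in\W^{1,p}(\Q_R,\R^n)$ be an embedding with $\det Df\ne0$ a.e. and
\[\sup_{\Q_R}\abs{f-\id}+\norm{Df-I}_{\LL^p(\Q_R)}<\delta.\]
Then there is a $\W^{1,p}$-homeomorphism $g\colon\Q_2\onto f(\Q_2)$ such that $g=f$ near $\partial\Q_2$, $g=\id$ on $\Q_1$, $\det Dg\ne0$ a.e., and $\norm{Dg-I}_{\LL^p(\Q_2)}<\epsilon$.
\end{proposition}

For $m=0,1,\dots$ tile the layer $1+2^{-m-1}\le\max_i\abs{x_i}\le1+2^{-m}$ by closed dyadic cubes of side $2^{-m-1}$. These cubes $Q$, with centers $c_Q$, fill $\Q_2\setminus\Q_1$. Put $Q^*=\frac54Q$. We say that a formal immersion $(u,A)$ has \emph{finite type} if the pairs
\[y\longmapsto\big(u(c_Q+\ell_Qy),\ \ell_QA(c_Q+\ell_Qy)\big),\qquad y\in[-\tfrac58,\tfrac58]^n,\]
form a finite set as $Q$ varies. The values of $u$ are not rescaled. So $u$ is bounded, and where it is genuine it magnifies each cube to unit size.

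\subsection*{Step 1} (An immersion of the skeleton)
Fix a smooth bump function $\beta\ge0$, positive on $[-\frac12,\frac12]^n$ and supported in $(-\frac58,\frac58)^n$. Fix a smooth $0\le\zeta\le1$ which vanishes on $\Q_{3/2}$ and equals $1$ off $\Q_{7/4}$. On $\R^n\setminus\Q_1$ put
\[u=\zeta x,\qquad A=\Big(\zeta+(1-\zeta)\sum_Q\ell_Q^{-1}\beta\big((x-c_Q)/\ell_Q\big)\Big)I.\]
This formal immersion has finite type and equals $(\id,I)$ near $\partial\Q_2$.

Color the cubes with finitely many colors so that the sets $Q^*$ of one color are disjoint. We treat the colors in turn. Suppose that $(u,A)$ has finite type and is genuine near the union $\Sigma$ of $\partial\Q_2$ and the boundaries of the cubes already treated. For a cube $Q$ of the next color apply Theorem~\ref{hirsch} with $P_0=\Sigma\cap Q^*$ and $P=P_0\cup\partial Q$. Cut off the time parameter of the deformation by a function which equals $1$ near $\partial Q$ and is supported in a small neighborhood of $\partial Q$. The result is genuine near $\partial Q$, and is unchanged near $\Sigma$ and off $Q^*$.

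After rescaling there are only finitely many data $(u,A,P_0)$, and we make one choice for each. So finite type persists. In the end $u$ is an immersion near every $\partial Q$, and $u=\id$ near $\partial\Q_2$.

Fix $0<\tau<1/100$, to be specified in Step~3. Inside each $Q$ precompose $u$ with a compactly supported diffeomorphism which expands $B(c_Q,\tau\ell_Q)$ over the part of $Q$ where $u$ is not an immersion. One rescaled diffeomorphism serves all cubes. We obtain a mapping $u$, still with finitely many rescaled restrictions, which is an immersion near
\[N=\bigcup_Q\big(Q\setminus B(c_Q,\rho_Q)\big),\qquad\rho_Q=2\tau\ell_Q.\]

\subsection*{Step 2} (The lift)
In this step constants may depend on $\tau$. By finiteness there are $c,C>0$ and $R>2$ such that $\abs u\le R-1$ and the following holds for $x\in N\cap Q$. The restriction of $u$ to $B(x,c\ell_Q)$ is a diffeomorphism onto a set containing $B(u(x),1/C)$, and on this ball
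\[\abs{Du}\le C/\ell_Q,\qquad\abs{(Du)^{-1}}\le C\ell_Q,\qquad\abs{D^2u}\le C/\ell_Q^2 .\]
For small $\delta$ there is therefore exactly one point $\hat f(x)\in B(x,c\ell_Q)$ with
\[u(\hat f(x))=f(u(x)),\]
and it satisfies
\begin{equation}\label{displ}
\abs{\hat f(x)-x}\le C\delta\ell_Q .
\end{equation}
In particular the definition does not depend on the cube containing $x$, and $\hat f=f$ near $\partial\Q_2$.

Locally $\hat f$ is $f$ composed on both sides with diffeomorphisms. It is injective. Indeed, if $\hat f(x)=\hat f(x')$, then $f(u(x))=f(u(x'))$, so $u(x)=u(x')$; and $x'\in B(x,c\ell_Q)$ by~\eqref{displ}, so $x'=x$. The chain rule gives
\[D\hat f(x)=Du(\hat f(x))^{-1}Df(u(x))\,Du(x),\]
whence $\abs{D\hat f-I}\le C\delta+C\abs{Df-I}\circ u$. Since $u$ has bounded multiplicity on $N\cap Q$,
\begin{equation}\label{lifted}
\int_{N\cap Q}\abs{D\hat f-I}^p\le C\delta^p\abs Q .
\end{equation}

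\subsection*{Step 3} (The fillings)
For small $\delta$, Lemma~\ref{fill} applies, after rescaling, to $\hat f$ on each annulus $\rho_Q\le\abs{x-c_Q}\le5\rho_Q$. Let $g$ be the resulting mapping on $B(c_Q,5\rho_Q)$. Put $g=\hat f$ on the rest of $\Q_2\setminus\Q_1$, and $g=\id$ on $\Q_1$.

The mapping $g$ sends $B(c_Q,4\rho_Q)$ into $B(c_Q,4.1\rho_Q)$. By~\eqref{displ}, no point outside $B(c_Q,5\rho_Q)$ is sent there. Also $\abs{g-\id}\le\ell_Q/2$ on $Q$, while $\dist(Q,\Q_1)\ge\ell_Q$. Thus $g$ is continuous and injective on $\Q_2$. It agrees with $f$ near $\partial\Q_2$, so $g(\Q_2)=f(\Q_2)$. Lemma~\ref{fill} and~\eqref{lifted} give
\[\int_{\Q_2\setminus\Q_1}\abs{Dg-I}^p\le C(n,p)\,\tau^n+C(n,p,\tau)\,\delta^p .\]
The continuous function $g-\id$ vanishes on $\Q_1$, so $g\in\W^{1,p}(\Q_2)$. Choosing first $\tau$ and then $\delta$ proves Proposition~\ref{replace}. \qed

\subsection*{Step 4} (Proof of Theorem~\ref{affine})
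Since $p>n-1$, a $\W^{1,p}_{\loc}$-homeomorphism is differentiable almost everywhere~\cite[Chapter~2]{HK}. Let $x_\circ$ be a point of differentiability and an $\LL^p$-Lebesgue point of $Dh$, with $L=Dh(x_\circ)$ invertible. As $r\to0$, the mappings $r^{-1}L^{-1}(h(x_\circ+rx)-h(x_\circ))$ tend to the identity uniformly and in $\W^{1,p}$ on every cube. So for every $\eta>0$ and all small $r$, Proposition~\ref{replace} modifies $h$ inside $x_\circ+r\Q_2$, keeping the image of this cube. The new homeomorphism is affine on $x_\circ+r\Q_1$, its Jacobian is nonzero a.e., and the mean value over $x_\circ+r\Q_2$ of the $p$-th power of the change in the gradient is below $\eta$.

Fix $0<\epsilon<1$. Let $K_0,K_1,\dots\subset\X$ be finite unions of closed cubes which cover $\X$, each listed infinitely often. Put $H_0=h$ and $U_0=\varnothing$. Suppose that $H_j$ is affine on each of finitely many disjoint open cubes with union $U_j$. By Vitali's theorem, finitely many disjoint cubes in $\operatorname{int}K_j\setminus\overline U_j$, admitting a replacement for $H_j$, cover half the measure of this set. Make these replacements to get $H_{j+1}$, and add the inner cubes to $U_j$. Then
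\[\abs{K_j\setminus U_{j+1}}\le(1-2^{-n-1})\abs{K_j\setminus U_j}.\]
We can require that $\norm{H_{j+1}-H_j}_{\W^{1,p}(\X)}\le2^{-j-1}\epsilon$. We can also require that each cube, and its image, have diameter less than $2^{-j-1}\epsilon$ times the minimum of $1$ and the distance to $\partial\X$, respectively $\partial\Y$.

Then $H_j$ and $H_j^{-1}$ converge uniformly, with limits taking values in $\Y$ and $\X$. The limits are inverse to each other. So $H=\lim H_j$ is a homeomorphism of $\X$ onto $\Y$. It is affine on the cubes of $U=\bigcup U_j$, a set of full measure. Moreover $H-h$ belongs to $\W^{1,p}_\circ(\X)$ and is at most $\epsilon$ in both norms. \qed

If all $K_j$ equal one set $K$, the same construction gives $H=h$ off $K$, and $K\setminus U$ is a compact null set. This is the version used in Section~\ref{final}.

\section{Expansion of thin sets}

In this section $1\le k\le n<p$. For a diffeomorphism $\psi$ of $\R^k$ and a measurable $\omega\ge0$ we write
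\[\psi^*\omega=(\omega\circ\psi)\,\abs{D\psi}^p,\qquad\text{so that}\quad(\psi\circ\chi)^*\omega\le\chi^*(\psi^*\omega).\]
Our motions will depend measurably on finitely many random variables, and $\Ex$ denotes expectation.

\begin{proposition}\label{expand}
There is $b=b(k,p)\ge2$ with the following property. For each $\lambda\ge1$ there are $\theta,M>0$ such that if $E$ is $\theta$-thin in $G\subset\R^k$, then some random motion $\psi_s$ in $G$ satisfies, for all $s$ and $\omega$,
\begin{enumerate}[(a)]
\item $\abs{D\psi_s}\le b$ and $\abs{\partial_s\psi_s}\le Mr(G)$;
\item $\Ex\int\psi_s^*\omega\le b\int\omega$ and $\Ex\int\omega\circ\psi_s\le M\int\omega$;
\item $\abs{D\psi_1}\le1/\lambda$ on $\psi_1^{-1}(E)$, and $\Ex\int\psi_1^*\omega\le\lambda^{-1}\int\omega$ if $\omega$ vanishes off $E$.
\end{enumerate}
\end{proposition}

It is essential that $b$ does not depend on $\lambda$. This comes from the following observation.

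\begin{lemma}\label{nest}
Let $G_0\Supset G_1\Supset\dots\Supset G_m$. For $1\le j\le m$ let $\psi^j_s$ be independent random motions in $G_{j-1}$ satisfying \textup{(a)--(c)} for $E=\overline G_j$ with constants $b,\lambda,M$. Then $\chi=\psi^m_1\circ\dots\circ\psi^1_1$ is the end of a random motion in $G_0$ satisfying \textup{(a)--(c)} for every $E\subset G_m$, with constants $b$, $\lambda^m$ and $M'(M,m)$. Moreover,
\begin{equation}\label{nested}
\abs{D\chi}\le b\lambda^{-l}\quad\text{on }\chi^{-1}(G_l\setminus G_{l+1}),\qquad0\le l<m .
\end{equation}
\end{lemma}

\begin{proof}
Put $z_j=\psi^j_1(z_{j-1})$. Since $\psi^j_1$ preserves $G_{j-1}$, the inclusion $z_j\in G_{j-1}$ implies $z_{j-1}\in G_{j-1}$. If $z_m\in G_l\setminus G_{l+1}$, then the factors with $j>l+1$ are the identity near $z_m$, and $z_j\in G_j$ for all $j\le l$. So the factor $j=l+1$ contributes at most $b$ to $\abs{D\chi(z_0)}$, and each of the first $l$ factors at most $1/\lambda$. If $z_m\in G_m$, all $m$ factors contribute at most $1/\lambda$. The same count applies to $\Ex\int\chi^*\omega$ when $\omega$ is supported in $G_l\setminus G_{l+1}$ or in $G_m$. It also applies to the families $\psi^j_s\circ\psi^{j-1}_1\circ\dots\circ\psi^1_1$, whose concatenation is the required motion.
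\end{proof}

We prove Proposition~\ref{expand} by induction on $k$. By Lemma~\ref{nest} and repeated use of Lemma~\ref{thin}(b), it suffices to treat $\lambda=2$, with any constants depending only on $k$ and $p$. We shall cover $E$ by cubes. Steps~1 and~2 use the induction hypothesis to handle the points near their faces. Steps~3 and~4 magnify their cores.

\subsection*{Step 1} (One face)
Let $F$ be a $(k-1)$-dimensional face of an axis-parallel cube of side $\ell$. Let $N(F,c)$ be its closed $c\ell$-neighborhood in the maximum norm, where $0<c\le1/100$, and put $N=N(F,10c)$. We claim that there is $b_1=b_1(k,p)\ge1$ with the following property. Given $c,\Lambda,\theta_1$, there are $\theta_0,M_1$ such that if $E$ is compact and $\abs{E\cap N}\le\theta_0\ell^k$, then some random motion $\chi_s$ in $\operatorname{int}N$ satisfies
\begin{enumerate}[(A)]
\item $\abs{D\chi_s}\le b_1$, $\abs{\partial_s\chi_s}\le b_1c\ell$, $\Ex\int\chi_s^*\omega\le b_1\int\omega$, $\Ex\int\omega\circ\chi_s\le M_1\int\omega$;
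\item $\abs{D\chi_1}\le1/\Lambda$ on $N(F,c)\cap\chi_1^{-1}(E)$, and $\Ex\int_{N(F,c)}\chi_1^*\omega\le\Lambda^{-1}\int_N\omega$ if $\omega$ vanishes off $E$;
\item $\chi_1^{-1}(E)\cap N$ lies in one of finitely many compact sets of measure at most $\theta_1\ell^k$.
\end{enumerate}
The finiteness in (C) makes all later choices measurable.

We may assume that $F=[0,1]^{k-1}\times\{0\}$. Write $x=(x',y)$ and $F'(t)=[-t,1+t]^{k-1}$. Let $0\le\alpha(x')\le1$ be smooth, equal to $1$ on $F'(4c)$ and supported in $F'(8c)$, with $\abs{\nabla\alpha}\le C/c$. For small $t>0$ let $q$ be a diffeomorphism of $\R$ with $0<q'\le3$, $q(y)=ty$ for $\abs y\le4c$, and $q(y)=y$ for $\abs y\ge8c$. For $\abs a\le c$ define
\[\kappa^a_s(x',y)=\big(x',\ y+s\alpha(x')[q(y-a)-(y-a)]\big).\]
This is a motion in $\operatorname{int}N$ with $\abs{D\kappa_s^a}\le C$ and speed at most $8c$. Substituting $y=a+v$ and integrating first in $a$, we find
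\begin{equation}\label{average}
\frac1{2c}\int_{-c}^c\int_N\omega\circ\kappa_s^a\,dx\,da\le11\int_N\omega .
\end{equation}

Let $E'_a$ be the set of $x'\in F'(2c)$ such that $(x',y)\in E$ for some $y$ with $\abs{y-a}\le4ct$. As $t\downarrow0$, these compact sets decrease to slices of $E$. So for small $t$ the mean of $\abs{E'_a}$ over $a$ is at most $\theta_0/c$. By~\eqref{average} and Chebyshev's inequality there is a compact set $\mathcal A\subset[-c,c]$ of length at least $c/2$ on which
\[\abs{E'_a}\le C\theta_0/c,\qquad\abs{N\cap(\kappa_1^a)^{-1}(E)}\le C\theta_0 .\]
Both sets are upper semicontinuous in $a$. After doubling $C$, we may enlarge them to compact sets that take only finitely many values. Choose $a$ uniformly at random in $\mathcal A$.

Put $\Lambda'=C_1\Lambda$ with $C_1=C_1(k,p)$ large. Apply the induction hypothesis, with $\lambda=\Lambda'$, to $E_a'$ in an envelope $G'\subset\R^{k-1}$. We obtain a random motion $\xi_s$ with constants $b'=b(k-1,p)$ and $M$. (For $k=1$ and small $\theta_0$ the set $E_a'$ is empty, and $\xi$ is absent.) Take $\theta_0$ and $t$ so small that $G'\subset F'(3c)$ and that $\gamma=t+2Mr(G')/c$ satisfies $\gamma\le1/\Lambda'$ and $M\gamma^p\le1/\Lambda'$.

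Let $0\le\sigma(y)\le1$ be smooth, equal to $1$ for $\abs y\le c$ and to $0$ for $\abs y\ge2c$, with $\abs{\sigma'}\le2/c$. The motion $\chi_s$ is $\kappa^a_s$ followed by the family
\[X_s(x',y)=\kappa_1^a\big(\xi_{s\sigma(y)}(x'),y\big).\]
Off the slab $F'(4c)\times[-2c,2c]$ we have $X_s=\kappa_1^a$. On the slab,
\[X_s(x',y)=\big(\xi_{s\sigma(y)}(x'),\,a+t(y-a)\big),\qquad\abs{DX_s}\le\abs{D\xi_{s\sigma(y)}}+\gamma .\]
Fix $a$ and $y$, and let $\omega_y(x')=\omega(x',a+t(y-a))$. By (b) for $\xi$, the expected integral of $X_s^*\omega$ over this slice of the slab is at most
\[2^p(b'+M\gamma^p)\int_{F'(4c)}\omega_y ,\]
and that of $\omega\circ X_s$ is at most $M\int_{F'(4c)}\omega_y$. Integration in $y$ and $a$, with~\eqref{average}, proves (A).

If $(x',y)\in N(F,c)$, then $\sigma(y)=1$ and $\xi_1(x')\in F'(2c)$. If in addition $X_1(x',y)\in E$, then $\xi_1(x')\in E'_a$. So (c) for $\xi$ gives $\abs{DX_1}\le2/\Lambda'$ at such points. When $\omega$ vanishes off $E$, we may restrict $\omega_y$ to $E'_a$, and (c) replaces $b'$ by $1/\Lambda'$ in the slice estimate. This proves (B). Finally, $X_1^{-1}(E)$ is contained in $(\kappa_1^a)^{-1}(E)\cup(\overline{G'}\times[-2c,2c])$, which proves (C) for small $\theta_0$.

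\subsection*{Step 2} (All faces)
By Lemma~\ref{thin}(b) we may assume that $E$ is thin in an open set $H$ and $\overline H$ is thin in $G$, with constants as small as we wish. Put $d_H=\dist(\cdot,\R^k\setminus H)$ and $\rho=\epsilon d_H$, where $\epsilon$ will be small. Tile $H$ by the maximal dyadic cubes with $\ell_Q\le\min_Q\rho$. Then $\ell_Q\le\rho\le3\ell_Q$ on $Q$, and the sides of neighboring cubes differ by at most a factor $2$. Let $\mathcal Q$ be the finite family of those cubes for which $2Q$ meets $E$.

Color the faces of these cubes with $m_0=m_0(k)$ colors so that the boxes $N(F,1/10)$ of one color are disjoint. Put $c_1=1/(100b_1)$ and $c_{i+1}=c_i/(10b_1)$. For $i=1,\dots,m_0$ in turn apply Step~1, with $c=c_i$, to all faces of color $i$ and to the set
\[E_{i-1}=(\chi^1\circ\dots\circ\chi^{i-1})^{-1}(E),\]
enlarged as in (C). Call the resulting diffeomorphism $\chi^i$. The required bounds on $\abs{E_{i-1}\cap N}$ follow from (C), by choosing the constants in reverse order, provided $E$ is thin enough in $H$ in terms of $\Lambda$ and $\epsilon$.

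Let $\chi=\chi^1\circ\dots\circ\chi^{m_0}$, $B=b_1^{m_0}$ and $c=c_{m_0}/2$. Both $B$ and $c$ depend only on $k$ and $p$. By (A), $\chi$ moves the points of each cube $Q$ by less than $\ell_Q/2$, so $\chi^{-1}(E)\subset\bigcup\mathcal Q$. For a face $F$ of color $i$, the composition of the factors after $\chi^i$ maps $N(F,c)$ into $N(F,c_i)$. Call $Q^\circ=(1-2c)Q$ the \emph{core} of $Q$, and let $\Gamma$ be the union of the sets $Q\setminus Q^\circ$, $Q\in\mathcal Q$. By (A) and (B), for $\omega$ vanishing off $E$,
\begin{align}
\abs{D\chi}&\le B, &\Ex\int\chi^*\omega&\le B\int\omega,\label{allfaces}\\
\abs{D\chi}&\le B/\Lambda\ \text{ on }\Gamma\cap\chi^{-1}(E), &\Ex\int_\Gamma\chi^*\omega&\le\frac{m_0B}\Lambda\int\omega .\label{frames}
\end{align}

\subsection*{Step 3} (Expansion of volume)
Let $K\ge1$. We show that if $\overline H$ is thin enough in $G$, there is a motion $\varphi_s$ in $G$ such that
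\begin{equation}\label{volume}
\begin{gathered}
\abs{D\varphi_s},\ \abs{D\varphi_s^{-1}}\le C_K,\qquad\abs{\partial_s\varphi_s}\le C_Kr(G),\\
\det D\varphi_1\ge K\quad\text{and}\quad\abs{D^2\varphi_1}\le C_K/d_H\quad\text{on }H .
\end{gathered}
\end{equation}
Take $V$ from Lemma~\ref{field} with $F=\overline H$. For small $d_0>0$ we have $\Div V\ge1$ on $N_{d_0}(H)$. Let $\varrho$ be a smooth function comparable to $d_H+d_0$, with $\abs{\nabla\varrho}\le C$ and $\abs{D^2\varrho}\le C/\varrho$. With a standard mollifier $\phi$ and a small $\gamma=\gamma(k)$ put
\[\widetilde V(x)=\int V\big(x+\gamma\varrho(x)y\big)\phi(y)\,dy .\]
For small $d_0$ this field has compact support in $G$. It satisfies $\abs{\widetilde V}\le Cr(G)$, $\abs{D\widetilde V}\le C$ and $\abs{D^2\widetilde V}\le C/\varrho$, and $\Div\widetilde V\ge1/2$ on $H$. For a small $t=t(k)$ the motion $\id+st\widetilde V$ is $2$-bi-Lipschitz, and its Jacobian at $s=1$ is at least $1+t/4$ on $H$. The image of $\overline H$ is again thin in $G$, with a fixed loss in the constant. Repeating the construction $C\log(2K)$ times gives~\eqref{volume}.

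\subsection*{Step 4} (Placing the cores)
Let $\mu\ge1$, $R=12\mu$ and $K=2^{k+1}(3R)^k$. Take $\varphi=\varphi_1$ from Step~3. In this step constants depend only on $k$, $p$ and $\mu$. Fix $\epsilon$ so small that $R\rho\circ\varphi^{-1}$ has a small Lipschitz constant. Tile $\varphi(H)$ by the maximal dyadic cubes $T$ with $\ell_T\le\min_TR\rho\circ\varphi^{-1}$. If $\varphi(Q)$ meets $T$, then
\begin{equation}\label{sizes}
4\mu\ell_Q\le\ell_T\le3R\ell_Q .
\end{equation}

The set $\varphi(\frac12Q)$ has measure at least $2(3R)^k\abs Q$ and meets boundedly many cubes $T$. So for a small constant $\gamma$ the numbers
\[w(Q,T)=\frac{\abs{\varphi(\frac12Q)\cap(1-\gamma)T}}{(3R)^k\abs Q}\]
satisfy $\sum_Tw(Q,T)\ge1$. By~\eqref{sizes}, $\sum_Qw(Q,T)\le1$. Hall's marriage theorem now assigns distinct cubes $T_Q$ to the cubes $Q\in\mathcal Q$, with $\varphi(x_Q)\in(1-\gamma)T_Q$ for some $x_Q\in\frac12Q$.

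Let $\alpha_s$ be a motion inside the cubes $Q$ which shrinks $(1-c)Q$ homothetically, by a fixed factor, onto a cube centered at $x_Q$. Choose the factor so that $e_Q=\varphi\circ\alpha_1$ embeds $(1-c)Q$ into $(1-\gamma/2)T_Q$. Translate the centers of $Q$ and $T_Q$ to the origin and rescale by $1/\ell_Q$. By~\eqref{volume} and~\eqref{sizes}, all embeddings $e_Q$ that can arise are uniformly bi-Lipschitz, are bounded in $\CC^2$, and take values in one of finitely many cubes. So they have a finite net in $\CC^1$ of any prescribed mesh.

For each member $e$ of the net, the disk theorem gives a motion inside $T_Q$ that carries $e$ to $x\mapsto\mu x$. If $e_Q$ is close to $e$ in $\CC^1$, then $\id+s\zeta\,(e_Q\circ e^{-1}-\id)$, with a cutoff function $\zeta$, is a motion carrying $e$ to $e_Q$ on the core. Hence there is a motion $\beta_s$ inside the cubes $T_Q$, with uniform bounds, such that $\beta_1\circ e_Q$ is a homothety of ratio $\mu$ on each $Q^\circ$.

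Put $\pi_s=(\beta_s\circ\varphi_s\circ\alpha_s)^{-1}$. This is a motion in $G$. It is $L$-bi-Lipschitz and has speed at most $Lr(G)$, where $L=L(k,p,\mu)$. On $\pi_1^{-1}(Q^\circ)$ the mapping $\pi_1$ is a homothety of ratio $1/\mu$.

\subsection*{Step 5} (Conclusion)
Let $\psi_s$ be the motion leading to $\chi$, followed by $\chi\circ\pi_s$. Suppose that $\psi_1(z)\in E$. Then $\pi_1(z)$ lies in a core or in $\Gamma$, so \eqref{allfaces} and~\eqref{frames} give
\[\abs{D\psi_1(z)}\le\max\{B/\mu,\ LB/\Lambda\}.\]
In the same way, if $\omega$ vanishes off $E$, then
\[\Ex\int\psi_1^*\omega\le\big(\mu^{k-p}B+L^{p+k}m_0B/\Lambda\big)\int\omega .\]
Since $p>k$, we can choose $\mu$ with $B/\mu\le1/2$ and $\mu^{k-p}B\le1/4$. This fixes $\epsilon$, $L$ and the required thinness of $\overline H$ in $G$. Next choose $\Lambda$ so that (c) holds with $\lambda=2$. This fixes the required thinness of $E$ in $H$. Properties (a) and (b) follow from (A) and the bounds for $\pi_s$. Proposition~\ref{expand} is proved. \qed

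\section{The proof of Theorem~\ref{main}}\label{final}

Now $k=n<p$ and $b=b(n,p)$. For an upper semicontinuous function $U\colon\R^n\to[0,\infty]$ and a diffeomorphism $\psi$ put $\psi^\sharp U=(U\circ\psi)\abs{D\psi}$. This function is again upper semicontinuous. The next lemma truncates $U$, except on a new set of arbitrarily small energy which is surrounded by lower values.

\begin{lemma}\label{truncate}
Let $E$ be compact, $U\le1$ off $E$, and $\int_E\max(U,1)^p\le\eta$, where $\eta>0$. There is $\delta>0$ such that for every $\eta'>0$ one can find an open set $O\supset E$, a diffeomorphism $\psi$ equal to the identity outside a compact subset of $O$, and a compact set $E'$ with $N_\delta(E')\subset O$, such that
\begin{enumerate}[(i)]
\item $\abs O\le C\eta$, $O\subset N_{C\eta^{1/n}}(E)$ and $\abs{\psi-\id}\le C\eta^{1/n}$, where $C=C(n,p)$;
\item $\psi^\sharp U\le b$ off $E'$, and $\psi^\sharp U\le1/2$ on $N_\delta(E')\setminus E'$;
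\item $\int_{E'}\max(\psi^\sharp U,1)^p\le\eta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_2$ be the constant of Lemma~\ref{thin}(a) for the thinness that Proposition~\ref{expand} requires when $\lambda=b^2$. Fix $\lambda\ge\max\{2C_2,(2b)^n\}$.

\emph{Reduction of the energy.} Starting from $U_0=U$ and $E_0=E$, we construct $U_i$ and compact sets $E_i$ with
\begin{equation}\label{tail}
U_i\le b^i\ \text{ off }E_i,\qquad\int_{E_i}\max(U_i,1)^p\le\eta\lambda^{-i}.
\end{equation}
Given these, apply Proposition~\ref{expand} with our $\lambda$ to $E_i$ in an envelope $H_i$. Select a realization $\psi_i$ of the end of the motion for which the integral bound in (c) holds with $\omega=U_i^p\mathbf 1_{E_i}$. Put
\[U_{i+1}=\psi_i^\sharp U_i,\qquad E_{i+1}=\psi_i^{-1}(E_i)\cap\{U_{i+1}\ge b^{i+1}\}.\]
Then~\eqref{tail} holds for $i+1$, and $E_{i+1}\subset H_i$. Both $\abs{\psi_i-\id}$ and the distance from points of $H_i$ to $E_i$ are at most $C(\eta\lambda^{-i})^{1/n}$.

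The set $K_l=\bigcup_{i\ge l}\overline H_i$ has measure at most $C\eta\lambda^{-l}$. It is compact. Otherwise some $z\notin K_l$ is a limit of points $z_m\in E_m$ along a sequence $m\to\infty$. The mappings $\Theta_m=\psi_l\circ\dots\circ\psi_{m-1}$ converge uniformly, because each factor is $b$-Lipschitz and $\lambda\ge(2b)^n$. They fix $z$, and $\Theta_m(z_m)\in E_l$. Hence $z\in E_l$, a contradiction. By~\eqref{tail},
\begin{equation}\label{levels}
U_m\le b^l\ \text{ off }K_l,\qquad0\le l\le m .
\end{equation}

\emph{Reduction of the size.} Fix $0<\delta\le\eta^{1/n}$ so that the closed $b\delta$-neighborhood $K^+$ of $K_0$ has measure at most $C\eta$. Let $m\ge2$. Choose an envelope $G_{m+1}$ of $K_m$. For $l=m,\dots,0$ choose an envelope $G_l$ of $\overline G_{l+1}\cup K_{l-1}$, where $K_{-1}=\varnothing$; when $l=2$, add $K^+$ to this set. These envelopes are taken with the constant $C_2$. Since $\lambda\ge2C_2$, we have $\abs{\overline G_l}\le C\eta\lambda^{-l}$.

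Apply Proposition~\ref{expand}, with $b^2$ in place of $\lambda$, to each pair $(\overline G_j,G_{j-1})$, and let $\chi$ be the composition from Lemma~\ref{nest}. Select a realization with
\[\int_{\chi^{-1}(E_m)}(\chi^\sharp U_m)^p\le\eta\lambda^{-m}.\]
Since $K_l\subset G_{l+1}$, \eqref{nested} and~\eqref{levels} give
\[\chi^\sharp U_m\le b^{1-l}\quad\text{on }\chi^{-1}(G_l\setminus G_{l+1}),\qquad0\le l\le m .\]
On $\chi^{-1}(G_{m+1}\setminus E_m)$ we have $\chi^\sharp U_m\le b^{-m-2}$, and off $G_0$ we have $\chi^\sharp U_m\le1$. Put
\[O=G_0,\qquad\psi=\psi_0\circ\dots\circ\psi_{m-1}\circ\chi,\qquad E'=\chi^{-1}(E_m)\cap\{\psi^\sharp U\ge1/2\}.\]
Then $\psi^\sharp U\le\chi^\sharp U_m$. As $\chi$ is $b$-Lipschitz, $N_\delta(E')\subset\chi^{-1}(K^+)\subset\chi^{-1}(G_2)$. This proves (ii). The integral in (iii) is at most $2^p\eta\lambda^{-m}$, which is below $\eta'$ for large $m$. The bounds in (i) are sums of geometric series.
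\end{proof}

\subsection*{Step 1} (The weight)
Choose a finite union of closed cubes $K\subset\X$ whose interior contains $\overline{\X'}$. Step~4 of Section~3 provides a homeomorphism $H$, as close to $h$ as we wish, and a compact null set $S\subset K$ such that $H$ is locally affine and invertible on $K\setminus S$. It suffices to approximate $H$. Define
\[W=\begin{cases}\infty&\text{on }S,\\ \max(1,\abs{DH})&\text{on }K\setminus S,\\ 1&\text{off }K.\end{cases}\]
This function is upper semicontinuous and locally in $\LL^p$. Given $\epsilon>0$, choose $\tau>1$ so large that the compact set $E^0=\{W\ge\tau\}$ satisfies $\int_{E^0}W^p\le\epsilon$. Put $\tau_i=2^{-i}\tau$ and $\eta_0=\epsilon/\tau^p$.

\subsection*{Step 2} (The change of variables)
Start with $\Psi_0=\id$. At stage $i$ we have a diffeomorphism $\Psi_i$, the weight $W_i=\Psi_i^\sharp W$, and a compact set $E^i$ such that
\[U^i=\max\big(\mathbf 1_{E^i}W_i/\tau_i,\ 1\big)\quad\text{satisfies}\quad\int_{E^i}(U^i)^p\le\eta_i .\]
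We also have $W_i\le\tau_iU^i$ on an open set $\mathcal N_i\supset E^i$, where $\mathcal N_0=\R^n$. Apply Lemma~\ref{truncate} to $U^i$ and $E^i$, and denote its output by $\delta_i$, $O_i$, $\psi^i$, $E^{i+1}$. Put
\[\Psi_{i+1}=\Psi_i\circ\psi^i,\qquad\mathcal N_{i+1}=N_{\delta_i}(E^{i+1}),\qquad\eta_{i+1}=2^p\eta'.\]
The number $\delta_i$ is known before $\eta'$ is chosen. So we may choose $\eta'$ so small that $\eta_{i+1}\le\eta_i/2$ and that, by (i), the next set $O_{i+1}$ will be compactly contained in $\mathcal N_{i+1}\subset O_i$.

Since $O_i\subset\mathcal N_i$, we have $W_{i+1}\le\tau_i(\psi^i)^\sharp U^i$ on $O_i$. Thus (ii) and (iii) give the hypotheses of stage $i+1$, together with
\begin{equation}\label{small}
W_j\le b\tau_i\ \text{ on }O_i\setminus O_{i+1}\quad(j>i),\qquad\int_{O_0}W_j^p\le C\epsilon\quad(j\ge0).
\end{equation}

The set $Z=\bigcap O_i$ is compact and null. Near each point outside $Z$, the sequence $\Psi_j$ is eventually constant. Since $\abs{D\Psi_j}\le W_j$ and $p>n$, Morrey's inequality and~\eqref{small} show that the sequence is equicontinuous. Therefore $\Psi_j$ converges uniformly to a mapping $\Psi$. The inverses $\Psi_{j+1}^{-1}=(\psi^j)^{-1}\circ\Psi_j^{-1}$ converge uniformly because $\sum\eta_j^{1/n}<\infty$. Hence $\Psi$ is a homeomorphism of $\R^n$. It is a diffeomorphism off $Z$, and $\Psi$ and all $\Psi_j$ are within $C\epsilon^{1/n}$ of the identity.

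\subsection*{Step 3} (The approximating mapping)
For small $\epsilon$ all $\Psi_j$ map $\X'$ into a fixed compact subset of $\operatorname{int}K$. Put $g=H\circ\Psi$ on $\X'$. This mapping is injective. It is the uniform limit of the mappings $H\circ\Psi_j$, whose gradients are bounded by $W_j$. So $g\in\W^{1,p}(\X')$ by~\eqref{small}.

If $z\notin Z$, then $W_j(z)<\infty$ for large $j$, so $\Psi(z)\notin S$. Hence $g$ is a smooth diffeomorphism near $z$. By~\eqref{small}, $\abs{Dg}\le b\,2^{-i}\tau$ on $O_i\setminus Z$. Thus the weak gradient of $g$, extended by zero on $Z$, is continuous, and $g\in\CC^1(\X')$.

Finally, $g=H$ off $O_0$, $\abs{Dg}\le b\tau$ on $O_0$, and $\tau^p\abs{O_0}\le C\epsilon$. Therefore
\[\int_{\X'}\abs{Dg-DH}^p\le2^p\int_{O_0}\big((b\tau)^p+W^p\big)\le C\epsilon .\]
Also $g\to H$ uniformly as $\epsilon\to0$. This proves (i)--(iii).

For (iv), choose $K$ so that its interior contains the set where $h$ is not a smooth diffeomorphism. Then $H$ is a smooth diffeomorphism on $\X\setminus S$. Define $W$ as before, but with a compact neighborhood $K'\subset\X$ of $K$ in place of $K$. For large $\tau$ we have $E^0\subset K$, so $O_0\Subset\operatorname{int}K'$ for small $\epsilon$. Then $g=H\circ\Psi$ is a $\CC^1$-homeomorphism of $\X$ onto $\Y$ which equals $h$ off $K'$, and the same estimates hold. \qed

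\section{Open questions}

\begin{questionstar}
Does Lemma~\ref{fill} hold for $n=4$? Both theorems would then hold in every dimension.
\end{questionstar}

\begin{questionstar}
Can the hypothesis $\det Dh\ne0$ be removed from Theorem~\ref{main}?
\end{questionstar}

\begin{questionstar}
If $\X$ is a ball, $n\ge5$ and $p>n$, can the mappings $h_\ell$ be chosen to be diffeomorphisms?
\end{questionstar}

\end{document}
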